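# Exponential decay of the mutual information in two-dimensional gapped ground states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the mutual information of two regions in the unique gapped ground state of a finite-range quantum spin system in two dimensions. We prove that
$$I(X:Y)\le C\exp\big(C(\log|X|)^2-c\,d(X,Y)\big)$$
for regions of any shape, uniformly in $Y$ and in the volume. The proof starts from two recent estimates of OpenAI for rectangles, the area law and a sublinear collar bound. Our main tool, valid in every dimension, is a Gaussian filter that turns a bound on the conditional mutual information across a layer into exponential decoupling. As consequences, a buffer of width $O((\log|X|)^2)$ suffices to recover an erased region $X$, to disentangle it from the rest of the system, and to implement any on-site symmetry restricted to it.

## 1 Introduction

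A spectral gap forces ground state correlations to decay. If $A$ and $B$ are supported in $X$ and $Y$, then $\omega(AB)-\omega(A)\omega(B)$ is exponentially small in $d(X,Y)$ [10, 13]. Bachmann, Du, Fraas and Wessel recently used Gaussian filters to extend this to spectral patches of finite width [1].

Such bounds test the state against one product of observables at a time. They do not show that the two regions are independent, which is what the mutual information $I(X:Y)$ measures. Expanding a general observable of $X\cup Y$ in products costs a factor exponential in $|X|$, so clustering controls $I(X:Y)$ only at distances of order $|X|$. This loss cannot be removed for general states: quantum expanders produce states with tiny two-point functions and large mutual information [9].

Gapped ground states are expected to behave better, and decay of the mutual information is often taken as a hypothesis. It is the first axiom of the entanglement bootstrap [18], and it underlies approximation results such as those of [15]. In one dimension, exponential decoupling follows from the gap [4]. In any dimension, superpolynomial decay holds throughout a gapped phase once it holds for one representative [21].

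In two dimensions, the first general results are in two recent preprints of OpenAI. The first proves the area law, together with a power-saving bound on the information across a collar [16]. The second shows that a union of boundedly many rectangles of size $t$ shares bounded information with the sites at distance $t^\beta$, for some $\beta<1$ [17]. It also obtains negligible information when the separation grows linearly away from finitely many points and exceeds a multiple of the logarithm of the system size. These statements cover neither a buffer of uniform subpolynomial width nor regions of general shape.

We prove that
$$I(X:Y)\le C\exp\big(C(\log|X|)^2-c\,d(X,Y)\big) \tag{1}$$
for all regions, in planar domains and on tori. We assume only finite range and a unique gapped ground state. The distance needed for decoupling thus drops from a power of $|X|$ to $(\log|X|)^2$, while $\log|X|$ is necessary. We do not obtain a polynomial prefactor in (1), and that question remains open.

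The proof has two new steps. First, we show that a gapped ground state cannot carry correlations through a thick layer without leaving a trace in it. If the conditional mutual information across the layer is small compared with its thickness, then the two sides decouple. This reduces (1) to a statement about a thin band along the boundary of $X$. Second, such a band is a thickened curve, and it can be halved by cutting one short seam. We reassemble it in $O(\log|X|)$ rounds, and after each round we use the gap to remove the information created at the seams.

Several ingredients come from earlier work. The local filter goes back to [6, 7, 8]. Using the gap to suppress a bounded, unconditional mutual information has precedents in one dimension [2, 8]. It is carried out in two dimensions in [16, 17], and [17] applies it repeatedly between geometric steps. Our seam estimate is a one-step version of the cell estimate of [17], whose geometry is close to that of [3].

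Section 2 fixes the setting. Section 3 constructs the local filter, and Section 4 proves the amplification estimate. Section 5 states and proves the main theorem. Section 6 derives its consequences for recovery, entanglement and symmetries.

## 2 Mathematical setup

The set $\Lambda$ is either a finite subset of the square lattice or a torus with $L\times L$ sites. We place the sites at half-integer coordinates in $\mathbb R^2$ or $(\mathbb R/L\mathbb Z)^2$. Rectangles are axis-parallel and have integer vertices, so no site lies on the boundary of one.

The distance $d$ is that of the sup norm, and $Z^{+r}=\{x: d(x,Z)\le r\}$. A planar set used as a subsystem stands for the sites of $\Lambda$ that it contains, and $|Z|$ is their number. Juxtaposition denotes disjoint union.

Each site carries $\mathbb C^q$. We write $\mathcal H_Z$ for the Hilbert space of $Z$ and $\mathcal A_Z$ for its algebra of operators.

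**Assumption 1 (Gap).** The Hamiltonian is $H=\sum_{Z\subset\Lambda}\Phi(Z)$, where $\Phi(Z)=\Phi(Z)^*\in\mathcal A_Z$ and, for some $b'>0$,
$$\sup_{x}\sum_{Z\ni x}\|\Phi(Z)\|\,e^{b'\operatorname{diam}Z}\le J .$$
It has a unique normalized ground state $\Omega$, separated from the rest of the spectrum by at least $\gamma>0$.

This assumption is in force throughout. Constants $C,c>0$ may change from line to line. They depend on $q,b',J,\gamma$ and on the parameters in the statement at hand, and never on $\Lambda$ or the regions involved.

Let $\omega=\langle\Omega,\cdot\,\Omega\rangle$ and $P=|\Omega\rangle\langle\Omega|$. Subtracting a constant from $H$, we write
$$H=\sum_xh_x,\qquad h_x=\sum_{Z\ni x}|Z|^{-1}\big(\Phi(Z)-\omega(\Phi(Z))\big).$$
Then $\omega(h_x)=0$, $H\Omega=0$ and $H\ge\gamma(1-P)$. Let $\tau_t(A)=e^{itH}Ae^{-itH}$. Let $\mathbb E_{x,r}$ be the normalized partial trace over the sites at distance greater than $r$ from $x$. We use the Lieb-Robinson bound in the following standard form [14].

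**Lemma 2.** There are $C,b,v>0$ such that, for all $x\in\Lambda$, $t\in\mathbb R$ and $r\ge0$,
$$\|\tau_t(h_x)-\mathbb E_{x,r}\tau_t(h_x)\|\le Ce^{b(v|t|-r)} .$$

Let $\rho_Z$ be the marginal of $\Omega$ on $Z$ and $S(Z)$ its entropy, with natural logarithms. For disjoint sets,
$$I(X:Y|W)=S(XW)+S(YW)-S(W)-S(XYW),$$
and $I(X:Y)$ is the case $W=\emptyset$. Strong subadditivity [12] says that this quantity is nonnegative. It is increasing in $X$ and in $Y$, it is at most $2S(X)$, and it obeys the chain rule
$$I(X_1X_2:Y|W)=I(X_1:Y|W)+I(X_2:Y|WX_1).$$
Since $\Omega$ is pure, $I(X:Y|W)=I(X:Y|W')$ whenever $\Lambda=XYWW'$. Together with the chain rule, this gives
$$I(X:Y|W)\le\min\big\{I(X:YW),\ I(X:\Lambda\setminus XW)\big\}. \tag{2}$$
The first bound is useful when $W$ is far from $X$, and the second when $W$ surrounds $X$.

We need three further known results. The fidelity is $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$.

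**Lemma 3.**

1. (Uhlmann [19]) Let $\psi_i\in\mathcal H\otimes\mathcal K_i$ purify $\rho_i$, with $\dim\mathcal K_1\le\dim\mathcal K_2$. There is an isometry $U:\mathcal K_1\to\mathcal K_2$ with $\langle\psi_2,U\psi_1\rangle=F(\rho_1,\rho_2)$.
2. (Fawzi and Renner [5]) There is a channel $\mathcal R$ from $W$ to $XW$ with $F(\rho_{XYW},\mathcal R(\rho_{YW}))\ge e^{-I(X:Y|W)/2}$.
3. (Continuity [20]) If $\|\rho_{XY}-\rho_X\otimes\rho_Y\|_1\le\delta$, then $I(X:Y)\le C|X|\sqrt\delta$.

## 3 A local ground state projection

For $\beta>0$, let $\varphi_\beta(t)=\beta\pi^{-1/2}e^{-\beta^2t^2}$. Then
$$\int dt\,\varphi_\beta(t)\,e^{itE}=e^{-E^2/4\beta^2}.$$
We use this filter to project a locally excited vector onto $\Omega$ by a local operator. The excitation may involve an auxiliary space $\mathcal K$ of any finite dimension, on which the observables of $\Lambda$ act trivially. It is essential that the error does not depend on that dimension.

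**Lemma 4.** For every $Z\subset\Lambda$ and $s\ge1$, there is $G\in\mathcal A_{Z^{+s}}$ with $0\le G\le1$ such that
$$\|(G-P)\,T\Omega\|\le C|Z|e^{-cs}$$
for every $\mathcal K$ and every contraction $T:\mathcal H_Z\to\mathcal H_Z\otimes\mathcal K$. In particular, $\|G\Omega-\Omega\|\le C|Z|e^{-cs}$.

*Proof.* If $Z=\emptyset$, take $G=1$. Otherwise choose $\beta^2=4bv^2/s$, so that
$$\int dt\,\varphi_\beta(t)e^{bv|t|}\le2e^{bs/16},\qquad \big\|e^{-H^2/4\beta^2}-P\big\|\le e^{-cs}. \tag{3}$$
Let $\tilde h_x=\int dt\,\varphi_\beta(t)\tau_t(h_x)$. Then $\sum_x\tilde h_x=H$. Since $Ph_x\Omega=0$,
$$\|\tilde h_x\Omega\|=\|e^{-H^2/4\beta^2}h_x\Omega\|\le Ce^{-cs}.$$
Lemma 2 and (3) give
$$\|\tau_t(\tilde h_x)-\mathbb E_{x,r}\tau_t(\tilde h_x)\|\le Ce^{bs/16}e^{b(v|t|-r)}. \tag{4}$$

Let $Z_1$ be the set of sites within distance $s/2$ of $Z$, and put
$$H_0=\sum_{x\in Z_1}\tilde h_x,\qquad H_1=\sum_{x\in Z_1}\mathbb E_{x,s/2}\tilde h_x\in\mathcal A_{Z^{+s}} .$$
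Since $|Z_1|\le(s+1)^2|Z|$, both $\|H_0\Omega\|$ and $\|H_1-H_0\|$ are at most $C|Z|e^{-cs}$.

Consider $\psi_t=e^{itH}T\Omega=\tau_t(T)\Omega$. As $H\Omega=0$,
$$(H-H_0)\psi_t=\sum_{x\notin Z_1}[\tilde h_x,\tau_t(T)]\,\Omega-\tau_t(T)H_0\Omega .$$
Each commutator has the same norm as $[\tau_{-t}(\tilde h_x),T]$, which we bound by (4) with $r=d(x,Z)-1$. At most $8m|Z|$ sites lie at distance $m$ from $Z$. Summing over $m>s/2$ gives
$$\|(H-H_1)\psi_t\|\le C|Z|\big(e^{bv|t|-3bs/16}+e^{-cs}\big).$$
By Duhamel's formula,
$$\|(e^{itH}-e^{itH_1})T\Omega\|\le C|Z|\big(e^{bv|t|-3bs/16}+|t|e^{-cs}\big).$$
Integrating against $\varphi_\beta$ and using (3) proves the claim with $G=e^{-H_1^2/4\beta^2}$. ∎

## 4 Amplification across a layer

We divide the system into an inner region $X$, a buffer $B$, a layer $M$ and an outer region $O$. The quantity $I(X:M|O)$ is the additional information about $X$ gained by adding the layer to $O$. In a general state it may vanish while $I(X:O)$ is large, as for a Bell pair shared by $X$ and $O$. The gap excludes this.

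**Proposition 5.** Let $s\ge1$ and $\Lambda=XBMO$, with $d(XB,O)>s$. Assume that $I(X:M|O)\le K$. If $X'\subset X$ and $O'\subset O$ are both at distance greater than $s$ from $BM$, then
$$I(X':O')\le C\,|XBM|^2\,e^{K-cs}.$$

*Proof.* Let $\epsilon=C|XBM|e^{-cs}$ bound the error in Lemma 4 for all subsets of $XBM$. We claim that
$$\|\rho_{X'O'}-\rho_{X'}\otimes\rho_{O'}\|_1\le48\,\epsilon e^{K}. \tag{5}$$
The proposition then follows from Lemma 3(3). We may assume $4\epsilon\le e^{-K/2}$, since (5) is trivial otherwise.

*Step 1: two ways of producing a copy of $X$.* Let $\tilde X$ be a copy of $X$, and let $\iota:\mathcal H_X\to\mathcal H_{\tilde X}$ be the identification. Lemma 3(2) gives a channel from $O$ to $\tilde XO$. Let
$$V:\mathcal H_O\to\mathcal H_O\otimes\mathcal K,\qquad \mathcal K=\mathcal H_{\tilde X}\otimes\mathcal E,$$
be a Stinespring isometry for it. The marginals of $V\Omega$ and $\iota\Omega$ on $\tilde XMO$ have fidelity at least $e^{-K/2}$. Their purifying systems are $XB\mathcal E$ and $B$, respectively.

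By Lemma 3(1), there is an isometry $U_0:\mathcal H_B\to\mathcal H_{XB}\otimes\mathcal E$ such that
$$U=U_0\otimes\iota:\mathcal H_{XB}\to\mathcal H_{XB}\otimes\mathcal K$$
satisfies $\langle V\Omega,U\Omega\rangle\ge e^{-K/2}$. Thus $U$ moves the original $X$ into the auxiliary space and prepares a new $X$ from the buffer.

*Step 2: overlap with the ground state.* Let $G$ be given by Lemma 4 for $Z=XB$. It is supported in $XBM$, so $GV=VG$. Therefore
$$e^{-K/2}\le|\langle VG\Omega,U\Omega\rangle|+\epsilon=|\langle V\Omega,GU\Omega\rangle|+\epsilon\le\|PU\Omega\|+2\epsilon .$$
Hence $PU\Omega=\eta\,\Omega\otimes\xi$ for a unit vector $\xi\in\mathcal K$ and some $\eta\ge\frac12e^{-K/2}$. Moreover,
$$\|GU\Omega-\eta\,\Omega\otimes\xi\|\le\epsilon. \tag{6}$$

*Step 3: an event in $BM$ after which $X'$ and $O'$ are independent.* The operator $GU_0$ maps $\mathcal H_{BM}$ to $\mathcal H_{XBM}\otimes\mathcal E$. So $E=U_0^*G^2U_0$ belongs to $\mathcal A_{BM}$, and $0\le E\le1$.

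For $A\in\mathcal A_{X'O'}$ with $\|A\|\le1$, let $\tilde A$ be the same operator with $X'$ replaced by its copy in $\tilde X$. Then $(GU)^*\tilde A\,GU=EA$. Define
$$\nu(A)=\langle\Omega\otimes\xi,\tilde A\,\Omega\otimes\xi\rangle .$$
This is a product state $\nu_{X'}\otimes\rho_{O'}$. By (6),
$$|\omega(EA)-\eta^2\nu(A)|\le2\epsilon,\qquad|\omega(E)-\eta^2|\le2\epsilon. \tag{7}$$

*Step 4: conditioning on this event has little effect.* Let $G'$ be given by Lemma 4 for $Z=BM$. It commutes with $A$, so $\omega(G'AE)=\omega(AG'E)$. The left side is within $\epsilon$ of $\omega(AE)$. The right side is within $\epsilon$ of $\omega(APE)=\omega(A)\omega(E)$.

Combining this with (7) gives $\eta^2|\omega(A)-\nu(A)|\le6\epsilon$ for all such $A$. Hence
$$\|\rho_{X'O'}-\nu_{X'}\otimes\rho_{O'}\|_1\le24\,\epsilon e^K .$$
Tracing out $O'$ gives the same bound for $\|\rho_{X'}-\nu_{X'}\|_1$, and (5) follows. ∎

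The unconditional version, which is of the type used in [16, 17], is a special case.

**Corollary 6.** Let $s\ge1$ and $X\subset X_1\subset\Lambda$, with $I(X:\Lambda\setminus X_1)\le K$. If $(X')^{+s}\subset X$, then
$$I(X':\Lambda\setminus X_1^{+2s})\le C\,|X_1^{+s}|^2\,e^{K-cs}.$$

*Proof.* Take $B=X_1\setminus X$, $M=X_1^{+s}\setminus X_1$ and $O=\Lambda\setminus X_1^{+s}$. Then $I(X:M|O)\le I(X:MO)\le K$, and Proposition 5 applies. ∎

**Remark 7.** The dimension entered Sections 3 and 4 only through the polynomial growth of balls. These results therefore hold on $\mathbb Z^D$ for every $D$.

## 5 Clustering of the mutual information

We say that $\Phi$ has range $R$ if $\Phi(Z)=0$ whenever the diameter of $Z$, in the nearest-neighbour graph of $\Lambda$, exceeds $R$.

**Theorem 8.** Let $\Lambda$ be a finite subset of the square lattice or a torus. Let $H$ satisfy Assumption 1 and have range $R$. There are $C,c>0$, depending only on $q,b',J,\gamma,R$, such that
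$$I(X:Y)\le C\exp\big(C(\log|X|)^2-c\,d(X,Y)\big)$$
for all nonempty disjoint $X,Y\subset\Lambda$.

We deduce this from a criterion that asks only for a power saving, and only for rectangles.

**Assumption 9 (Rectangles).** There are $a\in(0,1)$ and $C_0\ge1$ with the following property. For every integer $t\ge1$ and every rectangle $Q$ with sides at most $t$,
$$S(Q)\le C_0t,\qquad I(Q:\Lambda\setminus Q^{+\mu(t)})\le C_0t^a,\qquad\text{where }\mu(t)=\lceil C_0t^a\rceil .$$

**Theorem 10.** Under Assumptions 1 and 9, the bound of Theorem 8 holds with constants depending only on $q,b',J,\gamma,a,C_0$. Finite range is not required.

Assumption 9 is supplied by the following result of OpenAI.

**Proposition 11 ([16]).** Let $\Lambda$ be a finite subset of the square lattice. Let $H$ satisfy Assumption 1 and have range $R$. There is $C$, depending only on $q,J,\gamma,R$, such that:

1. For every $X\subset\Lambda$, $S(X)$ is at most $C$ times the number of edges between $X$ and $\Lambda\setminus X$.
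2. With $a=1-10^{-5}$, every rectangle $Q$ with sides at most $t$, where $t\ge C$, satisfies $I(Q:\Lambda\setminus Q^{+Ct^a})\le Ct^a$.

The first part is Theorem 1.1 of [16]. The second is the proposition "A sublinear collar bound" in Section 9 of [16], for a template consisting of one rectangle and the cut $A=\Lambda$. The clearance condition of that proposition is then empty. Section 3.1 of [17] restates the proposition and uses it with the same cut.

**Remark 12.**

1. Some dependence on $|X|$ is necessary. Fill the torus with $L$ decoupled horizontal AKLT rings, and let $X,Y$ be columns at distance $d\le L/4$. Pinsker's inequality and additivity give $I(X:Y)\ge c|X|9^{-d}$.
2. Uniqueness of the ground state is necessary. In a suitable ground state of the toric code, two parallel noncontractible bands share at least $\log2$ of information at any distance.
3. Proposition 11 is taken from a recent preprint. It is used only to deduce Theorem 8 from Theorem 10. Theorem 10 itself, which allows the exponentially decaying interactions of [1], does not depend on it.

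### Proofs

In the next two lemmas we assume Assumption 9. The first bounds the cost of joining two pieces by a rectangular seam. This cost need not be small, since it includes the topological entropy of [11]. We only need it to be sublinear.

**Lemma 13 (Seams).** Let $\mu=\mu(t)$ and $Q=[0,\lambda]\times[0,h]$, where $\lambda,h\in[3\mu,t]$. Let $W$ and $Y$ be disjoint sets of sites, neither of which meets $[0,\lambda]\times[-\mu,h+\mu]$. Assume that $W$ contains both $[-\mu,0]\times[0,h]$ and $[\lambda,\lambda+\mu]\times[0,h]$. Then
$$I(Q:Y|W)\le\kappa(t):=3C_0t^a+8C_0\mu .$$
The same holds for translates and rotations of this configuration.

*Proof.* Divide $Q$ into four parts:

- the middle, $Q_0=[\mu,\lambda-\mu]\times[0,h]$;
- the union $Q_1$ of the four corner squares of side $\mu$;
- the left strip, $Q_2=[0,\mu]\times[\mu,h-\mu]$;
- the right strip, $Q_3=[\lambda-\mu,\lambda]\times[\mu,h-\mu]$.

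Expand $I(Q:Y|W)$ by the chain rule in this order.

The set $YW$ does not meet $Q_0^{+\mu}$. By the first bound in (2), the first term is at most $C_0t^a$. The second term is at most $2S(Q_1)\le8C_0\mu$.

The third term is conditioned on $WQ_0Q_1$, which contains $Q_2^{+\mu}\setminus Q_2$. By the second bound in (2), this term is at most $I(Q_2:\Lambda\setminus Q_2^{+\mu})\le C_0t^a$. The fourth term is bounded in the same way. ∎

For an integer $\ell\ge1$, an *$\ell$-grid* is the graph formed by horizontal and vertical lines at integer positions, with consecutive spacings in $[8\ell,20\ell]$. On the torus we also require $L\ge100\ell$. Vertex-disjoint subgraphs of an $\ell$-grid are at distance at least $8\ell$. Put
$$p=\max\{2,(1-a)^{-1}\}.$$

**Lemma 14 (Bands).** There is $C_1$ such that the following holds for $N\ge16$ and $\ell\ge C_1(\log N)^p$. If $\Gamma$ is a union of vertex-disjoint cycles of an $\ell$-grid, with at most $N$ vertices in total, then
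$$I(\Gamma^{+2\ell}:\Lambda\setminus\Gamma^{+5\ell})\le1 .$$

*Proof.* Set
$$\mu=\mu(20\ell),\qquad\kappa=\kappa(20\ell),\qquad n=\lceil\log_2N\rceil+1,\qquad s=\lfloor\ell/2n\rfloor .$$
For $0\le k\le n$, let $r_k=3\ell-2ks$ and $r_k'=4\ell+2ks$. Then
$$2\ell\le r_k\le3\ell,\qquad4\ell\le r_k'\le5\ell,\qquad r_k+r_k'=7\ell .$$
For a path or cycle $\mathcal C\subset\Gamma$, define
$$I_k(\mathcal C)=I(\mathcal C^{+r_k}:\Lambda\setminus\mathcal C^{+r_k'}).$$

*Resetting the information.* We have $\kappa\le C\ell^a$ and $n\le C\log N$. The hypothesis on $\ell$ gives both $\ell/\log N\ge C_1\log N$ and $\ell/\log N\ge C_1^{1-a}\ell^a$. Taking $C_1$ large therefore ensures that $\mu\le\ell/2$, that $s\ge1$, and that
$$C\,(300N\ell^2)^2\,e^{3\kappa-cs}\le N^{-1},$$
where $C,c$ are the constants of Corollary 6. Since $|\mathcal C^{+5\ell}|\le300N\ell^2$, that corollary shows, for $k<n$, that
$$I_k(\mathcal C)\le3\kappa\quad\Longrightarrow\quad I_{k+1}(\mathcal C)\le N^{-1}. \tag{8}$$

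*Adding an edge.* Let $e$ be an edge of $\mathcal C$. Let $\mathcal C'$ be obtained by deleting $e$ and keeping its endpoints. Write $r=r_k$, $W=(\mathcal C')^{+r}$ and $Y=\Lambda\setminus\mathcal C^{+r_k'}$. In coordinates where $e=[0,\lambda]\times\{0\}$, we have $\mathcal C^{+r}=WQ$ with
$$Q=[r,\lambda-r]\times[-r,r].$$

We check the hypotheses of Lemma 13 with $t=20\ell$.

- Both sides of $Q$ have length between $2\ell$ and $20\ell$, and $2\ell\ge3\mu$.
- The set $W$ contains the squares of side $2r$ centred at the endpoints of $e$. These contain the two required strips.
- An edge of $\mathcal C'$ that touches $e$ has its $r$-neighbourhood in $\{x_1\le r\}$ or in $\{x_1\ge\lambda-r\}$.
- Every other edge is at distance at least $8\ell>2r+\mu$ from $e$, so its $r$-neighbourhood avoids $e^{+(r+\mu)}$. The set $Y$ also avoids $e^{+(r+\mu)}$.

Thus $I(Q:Y|W)\le\kappa$.

The graph $\mathcal C'$ consists of one or two paths. If there are two, the $r_k$-neighbourhood of each avoids the $r_k'$-neighbourhood of the other, because $7\ell<8\ell$. The chain rule and the first bound in (2) now give
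$$I_k(\mathcal C)\le\kappa+\sum_jI_k(\mathcal C_j'), \tag{9}$$
where the sum runs over the components of $\mathcal C'$.

*Induction.* We claim that $I_k(\mathcal C)\le\kappa$ for every $k\le n-1$ and every path with at most $2^k$ vertices. For $k=0$, the set $\mathcal C^{+r_0}$ is a square and $r_0'-r_0=\ell\ge\mu$. The claim then follows from Assumption 9.

Suppose the claim holds for $k$, and let $\mathcal C$ have at most $2^{k+1}$ vertices. If $\mathcal C$ is a single vertex, then $I_k(\mathcal C)\le\kappa$. Otherwise, deleting a middle edge leaves two paths with at most $2^k$ vertices each, and (9) gives $I_k(\mathcal C)\le3\kappa$. In both cases, (8) gives $I_{k+1}(\mathcal C)\le N^{-1}\le\kappa$. This proves the claim.

Now let $\mathcal C$ be a cycle of $\Gamma$. Deleting one edge leaves a path with at most $N\le2^{n-1}$ vertices. By (9), $I_{n-1}(\mathcal C)\le2\kappa$. By (8), $I_n(\mathcal C)\le N^{-1}$.

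There are at most $N$ cycles, at mutual distances at least $8\ell$. The chain rule and (2) bound $I(\Gamma^{+r_n}:\Lambda\setminus\Gamma^{+r_n'})$ by the sum of the $I_n(\mathcal C)$, which is at most $1$. The lemma follows because $r_n\ge2\ell$ and $r_n'\le5\ell$. ∎

*Proof of Theorem 10.* We first prove the bound with $(\log|X|)^p$ in place of $(\log|X|)^2$:
$$I(X:Y)\le C\exp\big(C(\log|X|)^p-c\,d(X,Y)\big). \tag{10}$$
Let $\ell=\lfloor d(X,Y)/100\rfloor$ and $N=16|X|$. If $\ell<C_1(\log N)^p$, then (10) follows from $I(X:Y)\le2|X|\log q$ after increasing $C$. We therefore assume $\ell\ge C_1(\log N)^p$.

*Two systems of curves around $X$.* Divide the plane or torus into cells by horizontal and vertical lines at integer positions, with spacings in $[28\ell,32\ell]$. This is possible on the torus because $L\ge2d(X,Y)\ge200\ell$. Let $D$ be the union of the closed cells that contain a site of $X$, and let $\sigma(x)=d(x,D)$.

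For $u\in\{6\ell,10\ell\}$, the lines at distance $u$ from the cell lines form an $\ell$-grid. The boundary $\Gamma_u$ of $D^{+u}$ is a subgraph of this grid with at most $16|X|$ vertices.

Every vertex of $\Gamma_u$ has degree two or four. Degree four would require a vertical line carrying both the left side of one enlarged cell and the right side of another. This is impossible, since the cell spacings exceed $2u$. Hence $\Gamma_u$ is a union of vertex-disjoint cycles, and Lemma 14 applies to it.

As sets of sites,
$$\{|\sigma-u|<2\ell\}\subset\Gamma_u^{+2\ell},\qquad\Gamma_u^{+5\ell}\subset\{|\sigma-u|\le5\ell\}. \tag{11}$$
The second inclusion holds because $\sigma$ is $1$-Lipschitz and equals $u$ on $\Gamma_u$. For the first, a site with $\sigma(x)>u$ is at distance $\sigma(x)-u$ from $D^{+u}$, and hence from its boundary. If $u-2\ell<\sigma(x)<u$, move each coordinate of $x$ by $2\ell$ towards the centre of its cell, stopping if it reaches the centre. The new point has $\sigma\ge\min\{\sigma(x)+2\ell,14\ell\}>u$. The segment from $x$ to that point therefore crosses $\Gamma_u$.

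*A layer with bounded conditional information.* At a site, $\sigma$ is zero or a half-integer. We can thus partition $\Lambda$ into
$$X_0=\{\sigma<\ell\},\qquad B=\{\ell<\sigma<4\ell\},\qquad O=\{\sigma>12\ell\},$$
$$M_1=\{4\ell<\sigma<8\ell\},\qquad M_2=\{8\ell<\sigma<12\ell\}.$$
Lemma 14 and (11), applied with $u=6\ell$ and $u=10\ell$ respectively, give
$$I(M_1:X_0O)\le1,\qquad I(M_2:X_0B)\le1 .$$
Let $M=M_1M_2$. Use the chain rule, then the first bound in (2) for $M_1$ and the second for $M_2$. This yields
$$I(X_0:M|O)=I(M_1:X_0|O)+I(M_2:X_0|OM_1)\le2 .$$

We have $d(X_0B,O)>\ell$. Moreover, $\sigma=0$ on $X$ and $\sigma\ge68\ell$ on $Y$. Thus $X\subset X_0$ and $Y\subset O$ are both at distance greater than $\ell$ from $BM$. Since $|X_0BM|\le(56\ell)^2|X|$, Proposition 5 with $s=\ell$ and $K=2$ gives
$$I(X:Y)\le C|X|^2\ell^4e^{-c\ell}.$$
This proves (10).

*Improving the exponent.* Apply (10) to a rectangle $Q$ with sides at most $t$. For every $\mu\ge\sqrt t$,
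$$I(Q:\Lambda\setminus Q^{+\mu})\le C\exp\big(C(2\log t)^p-c\sqrt t\,\big),$$
and the right side is bounded uniformly in $t$. Therefore Assumption 9 holds with $a=1/2$ and a larger $C_0$. For this value of $a$ we have $p=2$, and a second application of (10) proves the theorem. ∎

*Proof of Theorem 8.* For planar $\Lambda$, Proposition 11 implies Assumption 9. The finitely many small values of $t$ are absorbed in $C_0$.

Let $\Lambda$ be a torus and $Q$ a rectangle in it with sides at most $t$. Identify sites related by the reflections in the two axes through the centre of $Q$. The quotient is a box in the square lattice with at most four spins per site. Where there are fewer than four, add uncoupled spins in a field that gives each a unique ground state with gap $\gamma$.

The folded Hamiltonian has local dimension $q^4$, bounded range and strength, and a unique ground state with gap at least $\gamma$. The sets $Q$ and $Q^{+\mu}$ are the full preimages of a rectangle with sides at most $t$ and of its $\mu$-neighbourhood. Proposition 11, applied in the box, gives Assumption 9 for $Q$.

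In both cases, Theorem 10 applies. ∎

## 6 Applications: recovery, entanglement and symmetries

We conclude with four consequences. Each becomes effective once the buffer width $r$ exceeds a multiple of $(\log|X|)^2$, whatever the shape of $X$ and the size of the system.

**Corollary 15.** Under the hypotheses of Theorem 8 or Theorem 10, there are $C,c>0$ such that the following hold. For nonempty $X\subset\Lambda$ and $r\ge1$, put
$$B=X^{+r}\setminus X,\qquad Y=\Lambda\setminus X^{+r},\qquad\varepsilon=C\exp\big(C(\log|X|)^2-cr\big).$$

1. **Markov property.** If $X,W,Z$ are disjoint and $W\supset B$, then $I(X:Z|W)\le\varepsilon$.
2. **Recovery.** There is a channel $\mathcal R$ on $X^{+r}$ such that $\|\mathcal R(\mathcal N(P))-P\|_1\le\varepsilon$ for every channel $\mathcal N$ on $X$.
3. **Splitting.** There are an isometry $U:\mathcal H_B\to\mathcal K_1\otimes\mathcal K_2$ and unit vectors $\psi_1\in\mathcal H_X\otimes\mathcal K_1$ and $\psi_2\in\mathcal K_2\otimes\mathcal H_Y$ with $\|U\Omega-\psi_1\otimes\psi_2\|\le\varepsilon$.
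4. **Symmetries.** Let $u=\bigotimes_xu_x$ be a unitary that commutes with $H$, and let $u_X=\bigotimes_{x\in X}u_x$. There is a unitary $V$, supported on the sites of $X$ within distance $r$ of $\Lambda\setminus X$, with $\|u_X\Omega-V\Omega\|\le\varepsilon$.

*Proof.* Taking a fixed positive power of $\varepsilon$ only changes its constants. We use Pinsker's inequality and the standard bounds $1-F\le\frac12\|\rho-\sigma\|_1\le\sqrt{1-F^2}$.

For (1), the second bound in (2) gives $I(X:Z|W)\le I(X:Y)$.

For (2), purity gives $I(X:Y|B)=I(X:Y)$. Let $\mathcal R$ discard $X$ and then apply the channel from $B$ to $XB$ given by Lemma 3(2). This works for every $\mathcal N$, because $\operatorname{Tr}_X\mathcal N(P)=\rho_{BY}$.

For (3), choose purifications $\psi_1$ of $\rho_X$ and $\psi_2$ of $\rho_Y$ on sufficiently large spaces. Apply Lemma 3(1) to $\rho_{XY}$ and $\rho_X\otimes\rho_Y$.

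For (4), let $X_-=\{x\in X:d(x,\Lambda\setminus X)>r\}$ and $X^c=\Lambda\setminus X$. The state $\rho_{X_-X^c}$ is close to $\rho_{X_-}\otimes\rho_{X^c}$. Since the ground state is unique, $u\Omega$ is a multiple of $\Omega$, so $\rho_{X_-}$ is invariant under $u_{X_-}$. It follows that $\Omega$ and $u_X\Omega$ have close marginals on $X_-X^c$. Lemma 3(1) provides the unitary $V$ on $X\setminus X_-$. ∎

The second statement is a form of local stability that requires neither a small perturbation nor a gapped path. The fourth extends to discrete symmetries a mechanism used for the Hall effect in [1]. There, a $U(1)$ transformation of a region is replaced by a boundary operator by dressing the charge with a Gaussian filter. A discrete symmetry has no charge to dress, and decay of the mutual information takes the place of that construction.

## References

1. S. Bachmann, Z. Du, M. Fraas, T. Wessel, *Gaussian filters in quantum lattice systems: Applications to spectral flow, local perturbations, clustering, and the quantum Hall effect*, arXiv preprint (August 2025).
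2. F. G. S. L. Brandão, M. Horodecki, *Exponential decay of correlations implies area law*, Commun. Math. Phys. 333, 761 (2015).
3. S. Bravyi, D. Poulin, B. Terhal, *Tradeoffs for reliable quantum information storage in 2D systems*, Phys. Rev. Lett. 104, 050503 (2010).
4. W. De Roeck, M. Fraas, B. de O. Carvalho, *Pure gapped ground states of spin chains are short-range entangled*, arXiv:2511.14699.
5. O. Fawzi, R. Renner, *Quantum conditional mutual information and approximate Markov chains*, Commun. Math. Phys. 340, 575 (2015).
6. E. Hamza, S. Michalakis, B. Nachtergaele, R. Sims, *Approximating the ground state of gapped quantum spin systems*, J. Math. Phys. 50, 095213 (2009).
7. M. B. Hastings, *Solving gapped Hamiltonians locally*, Phys. Rev. B 73, 085115 (2006).
8. M. B. Hastings, *An area law for one-dimensional quantum systems*, J. Stat. Mech. P08024 (2007).
9. M. B. Hastings, *Entropy and entanglement in quantum ground states*, Phys. Rev. B 76, 035114 (2007).
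10. M. B. Hastings, T. Koma, *Spectral gap and exponential decay of correlations*, Commun. Math. Phys. 265, 781 (2006).
11. M. Levin, X.-G. Wen, *Detecting topological order in a ground state wave function*, Phys. Rev. Lett. 96, 110405 (2006).
12. E. H. Lieb, M. B. Ruskai, *Proof of the strong subadditivity of quantum-mechanical entropy*, J. Math. Phys. 14, 1938 (1973).
13. B. Nachtergaele, R. Sims, *Lieb-Robinson bounds and the exponential clustering theorem*, Commun. Math. Phys. 265, 119 (2006).
14. B. Nachtergaele, R. Sims, A. Young, *Quasi-locality bounds for quantum lattice systems. I*, J. Math. Phys. 60, 061101 (2019).
15. A.-R. Negari, F. Salek, Z. Zimborás, A. Harrow, P. Hayden, J. Eisert, *Approximation theorems for fermionic Gaussian states*, arXiv:2610.01860.
16. OpenAI, *A two-dimensional area law from a global spectral gap*, preprint (24 September 2026), github.com/openai/math.
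17. OpenAI, *Polynomial PEPS approximation of gapped square-grid ground states*, preprint (24 September 2026), github.com/openai/math.
18. B. Shi, K. Kato, I. H. Kim, *Fusion rules from entanglement*, Ann. Phys. 418, 168164 (2020).
19. A. Uhlmann, *The "transition probability" in the state space of a ∗-algebra*, Rep. Math. Phys. 9, 273 (1976).
20. A. Winter, *Tight uniform continuity bounds for quantum entropies*, Commun. Math. Phys. 347, 291 (2016).
21. J. Yi, K. Li, C. Liu, Z. Li, L. Zou, *Universal decay of mutual information and conditional mutual information in gapped pure- and mixed-state quantum matter*, arXiv:2510.22867.
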